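\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Sharp regularity threshold for nonlocal functionals]{Sharp regularity threshold for nonlocal functionals under growth conditions}
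\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the regularity theorem of Giaquinta and Giusti extends to nonlocal functionals. Suppose that the integrand lies between $1$ and $\Lambda$ times that of the $W^{s,p}$-energy, where $1<p<d$. Then minimizers are H\"older continuous if $\Lambda\le 1+c|\log(1-s)|^{p-1}$, and they can be unbounded if $\Lambda\ge 1+C|\log(1-s)|^{p-1}$. The positive result holds for quasiminimizers with non-standard growth and comes with a Harnack inequality. Regularity holds for every $\Lambda$ if and only if $sp\ge d$.
\end{abstract}

\maketitle

\section{Introduction}

This article studies whether the growth of a nonlocal functional, with no further structure, forces its minimizers to be regular. For local functionals it does. By the theorem of Giaquinta and Giusti \cite{GG82,GG84}, scalar minimizers of $\int F(x,u,\nabla u)$ are H\"older continuous as soon as $|\nabla u|^p\le F\le\Lambda|\nabla u|^p$, and DiBenedetto and Trudinger \cite{DT84} proved the Harnack inequality in the same generality. We show that the nonlocal analogue is false in general, and we find, up to constants, the range of $\Lambda$ in which it is true.

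We begin with the setting. Let $\Omega\subset\R^d$ be open and bounded, $s\in(0,1)$ and $1<p\le q$. The growth function $f:[0,\infty)\to[0,\infty)$ is always convex and differentiable, with $f(0)=0$, $f(1)=1$ and
\begin{equation}\label{eq:pq}\tag{$f_p^q$}
pf(t)\le tf'(t)\le qf(t)\quad\text{for all }t\ge0.
\end{equation}
We consider the functionals
\begin{equation}\label{eq:I}
\I(u)=(1-s)\iint_{(\Omega^c\times\Omega^c)^c}f\left(\frac{|u(x)-u(y)|}{|x-y|^s}\right)\frac{k(x,y,u(x),u(y))}{|x-y|^d}\dd y\dd x,
\end{equation}
where $k$ is a Borel function such that
\begin{equation}\label{eq:k}\tag{$k$}
1\le k(x,y,\xi,\xi')\le\Lambda .
\end{equation}
Thus \eqref{eq:I} covers every integrand depending on $x,y,u(x),u(y)$ that is comparable to the model one. Minimizers of $\I$ with given exterior values are $\Lambda$-quasiminimizers of the model energy, see Definition~\ref{def:Q}. Their far values are measured by
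\[
\Tail_f(u;x_0,R)=R^sf^{-1}\left((1-s)\int_{\R^d\setminus B_R(x_0)}f\left(\frac{|u(y)|}{|y-x_0|^s}\right)\frac{\dd y}{|y-x_0|^d}\right).
\]

Our main result consists of the following two theorems.

\begin{theorem}\label{thm:holder}
Let $0<s_0\le s<1$ and let $f$ satisfy \eqref{eq:pq}. There are $c_0,C>0$, depending only on $d,s_0,p,q$, with the following property. If
\begin{equation}\label{eq:range}
1\le\Lambda\le1+c_0|\log(1-s)|^{p-1},
\end{equation}
then every $\Lambda$-quasiminimizer $u$ in $\Omega$ belongs to $C^\alpha_{\mathrm{loc}}(\Omega)$ with $\alpha=\exp(-C\Lambda^{1/(p-1)})$. For $B_R=B_R(x_0)\subset\Omega$,
\begin{equation}\label{eq:holder}
\|u\|_{L^\infty(B_{R/2})}+R^\alpha[u]_{C^\alpha(B_{R/2})}\le\frac1\alpha\left[R^sf^{-1}\left(\fint_{B_R}f\left(\frac{|u|}{R^s}\right)\right)+\Tail_f(u;x_0,R)\right].
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $f(t)=t^p$ with $1<p<d$, let $0<s_0\le s<1$ and $\Omega=B_1$. There is $C_0=C_0(d,s_0,p)$ with the following property. If
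\[
\Lambda\ge1+C_0|\log(1-s)|^{p-1},
\]
then there are a coefficient $k$ that satisfies \eqref{eq:k} and is Lipschitz in $(\xi,\xi')$, and a smooth bounded exterior datum, for which $\I$ has a unique minimizer $u$, and $u(x)\to\infty$ as $x\to0$.
\end{theorem}

\begin{corollary}
Let $f(t)=t^p$ with $1<p<d$. Let $\Lambda_*(s)$ be the supremum of those $\Lambda$ for which all minimizers of all functionals \eqref{eq:I} with \eqref{eq:k} are locally bounded. Then
\[
c_0|\log(1-s)|^{p-1}\le\Lambda_*(s)-1\le C_0|\log(1-s)|^{p-1}\quad\text{for all }s\in[s_0,1).
\]
The same bounds hold for the thresholds of continuity and of H\"older continuity.
\end{corollary}

The absence of any restriction on $\Lambda$ in the local theorem is therefore a limiting phenomenon, and the limit is approached only at a logarithmic rate. We also identify the exponents for which no restriction is needed. In the remaining cases, singularities occur even for integrands that depend smoothly on the increment of $u$ and do not otherwise depend on $u$.

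\begin{theorem}\label{thm:dich}
Let $f(t)=t^p$, $p>1$, $d\ge1$ and $s\in(0,1)$.
\begin{enumerate}
\item[(i)] If $sp\ge d$, then $\Lambda$-quasiminimizers are locally H\"older continuous for every $\Lambda$.
\item[(ii)] If $sp<d$, there are $\Lambda$ and a coefficient $k=k(x,y,\xi-\xi')$ that satisfies \eqref{eq:k} and is smooth for $x,y\neq0$, such that $u(x)=|x|^{-(d-sp)/(2p)}$ is the unique minimizer of $\I$ in $B_1$ with its exterior values. One can choose $\Lambda$ locally bounded in $s$.
\end{enumerate}
\end{theorem}

In the range \eqref{eq:range} we obtain a counterpart of the DiBenedetto--Trudinger theorem.

\begin{theorem}\label{thm:harnack}
Under the assumptions of Theorem~\ref{thm:holder}, let $u\ge0$ in $B_R(x_0)\subset\Omega$. Then
\begin{equation}\label{eq:harnack}
\sup_{B_{R/2}(x_0)}u\le C\Big(\inf_{B_{R/2}(x_0)}u+\Tail_f(u;x_0,R/2)\Big),
\end{equation}
where $C$ depends only on $d,s_0,p,q$ and $\Lambda$.
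\end{theorem}

The content of \eqref{eq:harnack} is that $C$ is independent of $s$, while the tail carries the factor $1-s$. For $\Lambda>1$ the tail of $u$ cannot be replaced by a tail of $u_-$, see Remark~\ref{rem:noDG}.

Let us compare with earlier work. For coefficients $k=k(x,y)$ and power growth, H\"older estimates and Harnack inequalities hold for every $\Lambda$, see \cite{Kas09,CCV11,DKP14,DKP16}. Cozzi \cite{Coz17} introduced fractional De Giorgi classes and extended \cite{GG82} to energies with a non-differentiable potential. The interaction term there still has the form $k(x,y)|u(x)-u(y)|^p$. The growth condition \eqref{eq:pq} was treated by Chaker, Kim and Weidner \cite{CKW22,CKW23} and by Byun, Kim and Ok \cite{BKO23}; see \cite{Sch26} for interactions given by measures and \cite{MP96} for the local case. The Harnack inequality of \cite{CKW23} for \eqref{eq:I} with $k=k(x,y)$ is the starting point of this article. Cozzi and Sanz-Perela \cite{CS26} proved H\"older continuity in weak fractional De Giorgi classes for $sp\ge1$. Density estimates for quasiminimizers of the fractional perimeter are given in \cite[Appendix D]{DSVV26}. We are not aware of an earlier continuity result or counterexample for nonlocal quasiminimizers with $sp<d$.

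In contrast to the local case, quasiminimizers need not belong to a De Giorgi class. Truncation at a level produces an interaction between the two sides of that level, and this term has the wrong sign when $\Lambda>1$. We use a Hardy inequality to bound it by $(\Lambda-1)(1-s)$ times the full energy. This error does not shrink with the level set, so De Giorgi's iteration only gives a gain of size $\exp(-C\Lambda^{1/(p-1)})$ outside a small set. The exceptional sets are then carried through the iteration over scales. Comparing the error with the gain leads to \eqref{eq:range}.

The use of logarithmic levels to obtain a sharp exponential constant is in the spirit of Bombieri and Giusti \cite{BG72}. Guerra \cite{Gue26} recently showed that exponentially small H\"older exponents do occur for local linear equations. Our example for Theorem~\ref{thm:sharp} has exponentially flat plateaus, on which the long-range interactions dominate. The coefficients in both of our examples depend on $x$ and $y$, and we do not treat translation invariant integrands separately.

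\subsection*{Notation}
Unless stated otherwise, $c,C>0$ depend only on $d,s_0,p,q$ and may change at each occurrence, also in exponents. We write $u_\pm=\max\{\pm u,0\}$, $u\vee v=\max\{u,v\}$ and $p'=p/(p-1)$.

\subsection*{Outline}
Section~\ref{sec:prelim} contains definitions and auxiliary inequalities. In Sections~\ref{sec:cacc} and~\ref{sec:growth} we prove a Caccioppoli inequality and a growth lemma, both with an error term. H\"older regularity is proved in Section~\ref{sec:holder} and the Harnack inequality in Section~\ref{sec:harnack}. The unbounded minimizers are constructed in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Properties of growth functions}
The following consequences of convexity and \eqref{eq:pq} will be used without comment, see \cite[Section 2]{CKW23}:
\begin{gather*}
\min\{\lambda^p,\lambda^q\}f(t)\le f(\lambda t)\le\max\{\lambda^p,\lambda^q\}f(t),\\
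f(a)+f(b)\le f(a+b)\le2^q(f(a)+f(b)),\qquad f'(a)b\le q(f(a)+f(b)).
\end{gather*}

\subsection{Energies and quasiminimizers}
We set $\cC(S)=(S^c\times S^c)^c$ and
\begin{gather*}
Du(x,y)=\frac{|u(x)-u(y)|}{|x-y|^s},\qquad\dd\mu=(1-s)\frac{\dd y\dd x}{|x-y|^d},\\
\E(u;S)=\iint_{\cC(S)}f(Du)\dd\mu,\qquad\E_S(u)=\iint_{S\times S}f(Du)\dd\mu,\qquad \E_r=\E_{B_r}.
\end{gather*}

\begin{definition}\label{def:Q}
A measurable function $u:\R^d\to\R$ is a \emph{$\Lambda$-quasiminimizer} in $\Omega$ if $\E(u;S)<\infty$ and
\[
\E(u;S)\le\Lambda\,\E(v;S)
\]
for all measurable $S\Subset\Omega$ and all measurable $v$ with $v=u$ outside $S$.
\end{definition}

A minimizer of $\I$ with finite energy has this property: cancel the pairs outside $\cC(S)$ in $\I(u)\le\I(v)$ and use \eqref{eq:k}. Finiteness of the energy implies that $f(|u|)$ is locally integrable in $\R^d$ and that all tails are finite.

If $u$ is a $\Lambda$-quasiminimizer, then so is $\pm(u(x_0+R\,\cdot)-a)/H$, with respect to the growth function
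\begin{equation}\label{eq:scale}
t\mapsto f(Ht/R^s)/f(H/R^s),
\end{equation}
which again satisfies \eqref{eq:pq}. Rescaling always includes this change of $f$. Finally, if $0\le\zeta\le1$ is $\ell$-Lipschitz with $\ell\ge1$, then $|\zeta(x)-\zeta(y)|\le\ell\min\{1,|x-y|\}$, and so
\begin{equation}\label{eq:lip}
(1-s)\int_{\R^d}f(tD\zeta(x,y))\frac{\dd y}{|x-y|^d}\le C\ell^qf(t).
\end{equation}

\subsection{Functional inequalities}
Let $\chi=d/(d-s_0^2)>1$ and $\dd\nu=|x-y|^{s(1-s)}\dd\mu$. On $B_1\times B_1$ we have $\nu\le2\mu$ and $\nu(A\times B_1)\le C|A|$.

\begin{lemma}
For $B=B_r$ with $1/2\le r\le1$,
\begin{align}
\Big\|g-\fint_Bg\Big\|_{L^\chi(B)}&\le C\iint_{B\times B}Dg\dd\nu,\label{eq:S0}\\
\|f(|g|)\|_{L^\chi(B)}&\le C\E_B(g)+C\int_Bf(|g|).\label{eq:S1}
\end{align}
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{BBM02}, on the unit cube and for $1/2\le\sigma<1$,
\[
\Big\|g-\fint g\Big\|_{L^{d/(d-\sigma)}}\le C(d)(1-\sigma)\iint\frac{|g(x)-g(y)|}{|x-y|^{d+\sigma}}\dd y\dd x.
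\]
A bi-Lipschitz change of variables and the choice $\sigma=s^2$ give \eqref{eq:S0} if $s^2\ge1/2$. Otherwise we use the usual embedding of $W^{s_0^2,1}(B)$. As in \cite{CKW23}, we obtain \eqref{eq:S1} by applying \eqref{eq:S0} to $f(|g|)$, since $D[f(|g|)]\le q\,(f(|g(x)|)+f(|g(y)|)+f(Dg))$.
\end{proof}

\begin{lemma}
Let $d=1$ and $s\ge s_1:=(1+1/p)/2$. If $J=(0,l)$ and $\E_J(g)<\infty$, then $g$ has a continuous representative on $\overline J$, and
\begin{equation}\label{eq:morrey}
l\,f(l^{-s}\osc_Jg)\le C\E_J(g).
\end{equation}
If $g(0)=0$, then also
\begin{equation}\label{eq:hardy}
\int_Jf(|g(x)|/x^s)\dd x\le C\E_J(g).
\end{equation}
\end{lemma}

\begin{proof}
Let $J'\subset J$ be an interval of length $\lambda l$. By \eqref{eq:S0}, Jensen's inequality and scaling,
\[
\fint_{J'}\Big|g-\fint_{J'}g\Big|\le(\lambda l)^sf^{-1}\Big(\frac{C\E_J(g)}{\lambda l}\Big)\le\lambda^{s-1/p}\,l^sf^{-1}\Big(\frac{C\E_J(g)}l\Big).
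\]
Since $s-1/p\ge\kappa:=s_1-1/p>0$, Campanato's criterion gives continuity and \eqref{eq:morrey}.

Let $J_i=(2^{-i-1}l,2^{-i}l)$ and $o_i=|J_i|^{-s}\osc_{J_i}g$. On $J_i$ we have $|g(x)|/x^s\le\sum_{n\ge0}2^{-ns}o_{i+n}$. By convexity and $(s-\kappa)p\ge1$,
\[
\int_{J_i}f(|g|/x^s)\le C|J_i|\sum_{n\ge0}2^{-n\kappa}f(2^{-n(s-\kappa)}o_{i+n})\le C\sum_{n\ge0}2^{-n\kappa}|J_{i+n}|f(o_{i+n}).
\]
Apply \eqref{eq:morrey} on $J_{i+n}$ and sum over $i$.
\end{proof}

The next lemma is the source of smallness in Theorem~\ref{thm:holder}.

\begin{lemma}\label{lem:cross}
If $B\subset\R^d$ is a ball and $g=0$ on $S\subset B$, then
\[
\iint_{S\times B}f(Dg)\dd\mu\le C(1-s)\E_B(g).
\]
\end{lemma}

\begin{proof}
This is trivial for $s<s_1$, so let $s\ge s_1$. In polar coordinates, $\mu$ is a superposition of the corresponding one-dimensional measures over all lines. Hence we may assume that $d=1$, $|S|>0$ and that $g$ is continuous on $\overline B$. Let $\rho$ be the distance to the zero set of $g$. For $g(y)\ne0$,
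\[
\int_Sf\Big(\frac{|g(y)|}{|x-y|^s}\Big)\frac{\dd x}{|x-y|}\le Cf\Big(\frac{|g(y)|}{\rho(y)^s}\Big).
\]
Now apply \eqref{eq:hardy} on each component of $B\cap\{g\neq0\}$, at each endpoint where $g$ vanishes. The factor $1-s$ in $\mu$ remains.
\end{proof}

\subsection{Iteration lemmas}

\begin{lemma}\label{lem:hole}
Let $M,n\ge1$ and let $\phi:[r,R]\to[0,\infty)$ be nondecreasing. Suppose that $\phi(\rho)\le M(\phi(\rho')-\phi(\rho))+X(\rho'-\rho)^{-n}$ for all $\rho<\rho'$. Then $\phi(r)\le C(n)M^{n+1}X(R-r)^{-n}$.
\end{lemma}

\begin{proof}
This is hole-filling \cite{Wid71,GG82}. With $\vartheta=M/(M+1)$ we have $\phi(\rho)\le\vartheta\phi(\rho')+X(\rho'-\rho)^{-n}$. Iterate with steps of length $(1-\tau)\tau^i(R-r)$, where $\tau=\vartheta^{1/(2n)}$.
\end{proof}

\begin{lemma}\label{lem:iter}
Let $A>0$, $b\ge1$ and $\kappa=(2^\chi A)^{-1/(\chi-1)}b^{-1/(\chi-1)^2}$. Let $Y_i\ge0$ satisfy $Y_0\le\kappa/2$ and $Y_{i+1}\le Ab^i(Y_i+\eps)^\chi$ for $i<n$. Then $\min_{i\le n}Y_i\le\max\{\eps,\kappa2^{-\chi^n}\}$.
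\end{lemma}

\begin{proof}
As long as $Y_i>\eps$, the numbers $Z_i=b^{i/(\chi-1)}Y_i/\kappa$ satisfy $Z_{i+1}\le Z_i^\chi$.
\end{proof}

\section{Caccioppoli inequality}\label{sec:cacc}

In this section and the next, $u$ is a $\Lambda$-quasiminimizer in $B_1$, with arbitrary $\Lambda\ge1$. We write $A_{h,R}=B_R\cap\{u<h\}$ and
\[
\cT(g)=(1-s)\int_{B_1^c}f\Big(\frac{|g(y)|}{|y|^s}\Big)\frac{\dd y}{|y|^d},\qquad\cN(g)=\int_{B_1}f(|g|)+\cT(g).
\]
The error term is
\[
\cR(u)=(\Lambda-1)\Big[(1-s)\Big(1+\int_{B_1}f(|u|)\Big)+\cT(u)\Big].
\]
Since $\cT(1)\le C(1-s)$, we have $\cR(a\pm u)\le C\cR(u)$ for $|a|\le2$. We estimate the energy gained by truncation,
\begin{equation}\label{eq:Gamma}
\Gamma_h(u):=f(Du)-f(D(u\vee h))\ge f(D(u-h)_-).
\end{equation}
It contains the additional nonlocal term used in \cite{CCV11,Coz17}.

\begin{proposition}\label{prop:cacc}
For $0\le h\le1$ and $1/2\le r<R\le3/4$,
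\[
\iint_{B_r\times B_r}\Gamma_h(u)\dd\mu\le\frac{C}{(R-r)^{d+q}}\Big(\Lambda f(h)|A_{h,R}|+\Lambda^CX\Big),
\]
where $X=\int_{B_R}f(u_-)+\cN(u_-)|A_{h,R}|+\cR(u)$.
\end{proposition}

For the sharp range \eqref{eq:range} it is essential that the first term is linear in $\Lambda$. A \emph{cutoff for $(r,R)$} is a $2/(R-r)$-Lipschitz function $\zeta$ with $\one_{B_r}\le\zeta\le\one_{B_{(r+R)/2}}$.

\begin{lemma}
Let $1/2\le r<R\le15/16$, let $\zeta$ be a cutoff for $(r,R)$, and let $S\subset B_{(r+R)/2}$. If $\E_R(g)<\infty$, then
\begin{equation}\label{eq:cut}
\E((1-\zeta)g;S)\le C\big(\E_R(g)-\E_r(g)\big)+\frac{C}{(R-r)^{d+q}}\Big(\int_{B_R\setminus B_r}f(|g|)+|S|\,\cN(g\one_{B_R^c})\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
\E_{7/8}(u)\le C\Lambda^C\cN(u\one_{B_{7/8}^c}).
\end{equation}
\end{lemma}

\begin{proof}
Pairs in $B_r\times B_r$ do not contribute to \eqref{eq:cut}. For $x\in B_R\setminus B_r$ and $y\in B_R$, use $D((1-\zeta)g)\le Dg+|g(x)|D\zeta$ and \eqref{eq:lip}. For $x\in S$ and $y\notin B_R$, use $|x-y|\ge(R-r)|y|/2$ and bound the increment by $|g(x)|\one_{B_r^c}(x)+|g(y)|$. This proves \eqref{eq:cut}.

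For \eqref{eq:energy}, compare $u$ with $(1-\zeta)u$ on $S=B_{(r+R)/2}$. Then apply \eqref{eq:cut} and Lemma~\ref{lem:hole} on $[7/8,15/16]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cacc}]
Let $r\le\rho<\rho'\le R$ and let $\zeta$ be a cutoff for $(\rho,\rho')$. Let $0\le\psi\le h$ vanish outside $B_\rho$ and have Lipschitz constant at most $8h/(R-r)$. Put
\[
\Psi=\psi-(1-\zeta)u_-,\qquad v=u\vee\Psi,\qquad S=\{u<\Psi\},\qquad g=(u-\psi)_+ .
\]
Then $S\subset A_{h,R}\cap\{\zeta>0\}$, $v=\Psi+g$, and $g=0$ on $S$.

The function $f(Du)-f(Dv)$ vanishes outside $\cC(S)$. It is at least $-f(D\Psi)$, because $Dv\le Du\vee D\Psi$. So for every ball $B$, quasiminimality gives
\begin{align*}
\iint_{B\times B}\big(f(Du)-f(Dv)\big)\dd\mu&\le(\Lambda-1)\E(v;S)+\E(\Psi;S)\\
&\le C\Lambda\E(\Psi;S)+C(\Lambda-1)\E(g;S).
\end{align*}
By Lemma~\ref{lem:cross}, $S\subset B_{3/4}$ and $g\le|u|$,
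\[
\E(g;S)\le C(1-s)\Big(\E_{7/8}(g)+\int_{B_1}f(|u|)\Big)+C\cT(u).
\]
By \eqref{eq:energy} and \eqref{eq:lip}, $\E_{7/8}(g)\le C\Lambda^C\cN(u)+C(R-r)^{-q}$. Hence $(\Lambda-1)\E(g;S)\le C\Lambda^C(R-r)^{-q}\cR(u)$. Using \eqref{eq:cut} for $u_-$, we arrive at
\begin{equation}\label{eq:basic}
\iint_{B\times B}\big(f(Du)-f(Dv)\big)\dd\mu\le C\Lambda\Big(\E(\psi;S)+\E_{\rho'}(u_-)-\E_\rho(u_-)\Big)+\frac{C\Lambda^CX}{(\rho'-\rho)^{d+q}}.
\end{equation}

We use this twice. Let $r_1=(r+R)/2$. First take $\psi=0$ and $B=B_\rho$. Then $v=u_+$ in $B$, and the left side is at least $\E_\rho(u_-)$. Lemma~\ref{lem:hole} on $[r_1,R]$ yields $\E_{r_1}(u_-)\le C\Lambda^C(R-r)^{-d-q}X$.

Next take $\rho=(r+r_1)/2$, $\rho'=r_1$ and $B=B_r$, and let $\psi$ be $h$ times a cutoff for $(r,\rho)$. Then $v=u\vee h$ in $B$, and $\E(\psi;S)\le C(R-r)^{-q}f(h)|A_{h,R}|$ by \eqref{eq:lip}. The claim follows from \eqref{eq:basic}.
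\end{proof}

\section{Growth lemma}\label{sec:growth}

We now prove a growth lemma with a small exceptional set.

\begin{proposition}\label{prop:growth}
There are $N,L_0\ge1$, depending only on $d,s_0,p,q$, with the following property. Let $L\ge L_0\Lambda^{1/(p-1)}$ be an integer, $\delta=2^{-3L-1}$ and $2^{-\chi^L}\le\eps\le1$. Assume that
\[
\cN(u_-)\le\delta^N\qquad\text{and}\qquad\cR(u)\le\delta^N\eps .
\]
\begin{enumerate}
\item[(a)] We have $\int_{B_{5/8}}f((u+\delta/2)_-)\le\delta^N\eps$.
\item[(b)] If $|B_{1/2}\cap\{u\ge1\}|\ge|B_{1/8}|$, then $|A_{\delta,1/2}|+\int_{B_{1/2}}f((u-\delta)_-)\le C\eps$.
\end{enumerate}
\end{proposition}

The following pointwise inequality replaces the chain rule for $\log u$.

\begin{lemma}\label{lem:log}
Let $h_j=2^{-j}$ and $z_j=\min\{1,(u-h_j)_-/h_{j+1}\}$. Let $w=\sum_{j\in J}z_j$, where $J$ is a finite set of consecutive integers. Then
\[
(Dw)^p\le C+C\sum_{j\in J}\frac{\Gamma_{h_j}(u)}{f(h_j)}\quad\text{on }B_1\times B_1.
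\]
\end{lemma}

\begin{proof}
Let $u(x)<u(y)$, and let $n$ be the number of $j\in J$ with $z_j(x)\ne z_j(y)$. By \eqref{eq:Gamma},
\[
(Dz_j)^p\le1+\frac{f(h_{j+1}Dz_j)}{f(h_{j+1})}\le1+2^q\frac{\Gamma_{h_j}(u)}{f(h_j)},
\]
which settles the case $n\le3$.

If $n\ge4$, let $j+1$ be the largest of these indices and put $h=h_j$. Then $u(x)<h/2$ and $u(y)>2^{n-3}h$, so $u(y)-h\ge2^{n-4}h$. With $\rho=|x-y|^s\le2$, convexity gives
\[
\Gamma_h(u)\ge f'\Big(\frac{2^{n-4}h}\rho\Big)\frac h{2\rho}\ge2^{3-n}f\Big(\frac{2^{n-4}h}\rho\Big)\ge c\,2^{n(p-1)}\rho^{-p}f(h).
\]
This suffices, since $Dw\le n/\rho$ and $p>1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Note that $\Lambda\le L^{p-1}\le\delta^{1-p}$. The constants in the two recursions below do not depend on $N$ or $L_0$.

(a) Let
\[
u_i=u+(1-2^{-i})\frac\delta2,\qquad \tilde u_i=\frac{u_i+u_{i+1}}2,\qquad r_i=\frac58+\frac{2^{-i}}8,\qquad Y_i=\int_{B_{r_i}}f((u_i)_-),
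\]
and put $\lambda_i=f(2^{-i-3}\delta)$. Then $|B_{r_i}\cap\{\tilde u_i<0\}|\le Y_i/\lambda_i$. Proposition~\ref{prop:cacc} for $\tilde u_i$ with $h=0$, together with \eqref{eq:S1}, gives
\[
\|f((\tilde u_i)_-)\|_{L^\chi(B_{r_{i+1}})}\le\delta^{-C}C^i(Y_i+\delta^N\eps).
\]
On $\{u_{i+1}<0\}$ we have $f((\tilde u_i)_-)\ge\lambda_i$. Therefore
\[
Y_{i+1}\le\lambda_i^{1-\chi}\int_{B_{r_{i+1}}}f((\tilde u_i)_-)^\chi\le\delta^{-C}C^i(Y_i+\delta^N\eps)^\chi .
\]
Since $Y_0\le\delta^N$, Lemma~\ref{lem:iter} applies when $N$ is large. Thus $Y_i\le\delta^N\eps$ for some $i$, which proves (a).

(b) Let $\bar u=u+\delta$. For $0\le j\le3L$ we have $f(h_j)\ge\delta^q$. We increase $N$ so that $\Lambda^C\delta^{N-q}\le1$, with $C$ from Proposition~\ref{prop:cacc}. That proposition and (a) give, for $1/2\le r<R\le5/8$,
\begin{equation}\label{eq:level}
\iint_{B_r\times B_r}\frac{\Gamma_{h_j}(\bar u)}{f(h_j)}\dd\mu\le\frac{C\Lambda}{(R-r)^{d+q}}\big(|B_R\cap\{\bar u<h_j\}|+\eps\big).
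\end{equation}
Let $n_i=\lceil2^{-i}L\rceil$, $m_0=0$ and $m_{i+1}=m_i+n_i$, so that $m_L\le3L$. Put $r_i=1/2+2^{-i}/8$ and $a_i=|B_{r_i}\cap\{\bar u<h_{m_i}\}|$.

For $i<L$, let $w$ be the function of Lemma~\ref{lem:log} for $\bar u$ and $J=\{m_i,\dots,m_{i+1}-1\}$. It equals $n_i$ on $\{\bar u<h_{m_{i+1}}\}$, and it vanishes on $\{\bar u\ge h_{m_i}\}\supset\{u\ge1\}$. In $B_{r_{i+1}}\times B_{r_{i+1}}$, the set $\{Dw\ne0\}$ has $\nu$-measure at most $Ca_i$. By \eqref{eq:S0}, H\"older's inequality, Lemma~\ref{lem:log} and \eqref{eq:level},
\[
n_ia_{i+1}^{1/\chi}\le C\iint_{B_{r_{i+1}}\times B_{r_{i+1}}}Dw\dd\nu\le Ca_i^{1/p'}\big(C^i\Lambda n_i(a_i+\eps)\big)^{1/p}.
\]
Since $\Lambda n_i^{1-p}\le(2^i/L_0)^{p-1}$, it follows that
\[
a_{i+1}\le C^{i+1}L_0^{-\chi/p'}(a_i+\eps)^\chi .
\]
Fix $L_0$ so large that $\kappa\ge2|B_1|$ in Lemma~\ref{lem:iter}. The sequence $a_i$ is nonincreasing, so $a_L\le C\eps$. As $h_{m_L}\ge2\delta$, we get $|A_{\delta,1/2}|\le C\eps$. The integral is bounded by (a) and $(u-\delta)_-\le\one_{\{u<\delta\}}+\bar u_-$.
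\end{proof}

\section{H\"older regularity}\label{sec:holder}

Local boundedness is not available in advance. We therefore control the distance of $u$ from a sequence of shrinking intervals in an integral sense.

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Let $L=\lceil L_1\Lambda^{1/(p-1)}\rceil$, $\delta=2^{-3L-1}$ and
\[
\theta=\delta^{(N+1)/s_0},\qquad\eps=\theta^{d+q}\delta^{N+1}.
\]
We choose $L_1=L_1(d,s_0,p,q)\ge L_0$ so large that $\eps\ge2^{-\chi^L}$, and that $C\delta\le1/2$ for the constants $C$ in the induction step below.

We have $\delta^{N+1}\eps\ge\exp(-C_1\Lambda^{1/(p-1)})$ with $C_1=C_1(d,s_0,p,q)$. Let $K=|\log(1-s)|$. If $c_0$ is small, \eqref{eq:range} implies $C_1\Lambda^{1/(p-1)}\le C+K/2$ and $(\Lambda-1)(1-s)\le c_0K^{p-1}e^{-K}$. Decreasing $c_0$ further, we obtain
\begin{equation}\label{eq:small}
(\Lambda-1)\varkappa\le\delta^{N+1}\eps,\qquad\text{where }\varkappa:=\max\{1-s,\ \delta^{N+1}\eps/\Lambda\}\in[\delta^C,1].
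\end{equation}

Fix $x_1\in B_{R/2}(x_0)$. Given an interval $I$ and $r\le R/4$, rescale $B_r(x_1)$ to $B_1$ and $I$ to $[0,2]$ as in \eqref{eq:scale}. We call $(I,r)$ \emph{admissible} if, after this rescaling, $g=\dist(u,[0,2])$ satisfies
\[
\int_{B_1}f(g)\le\frac{\delta^N}2,\qquad\cT(g)\le\frac{\varkappa\delta^N}2 .
\]

\emph{Induction step.} We claim that if $(I,r)$ is admissible, then so is $(I',\theta r)$ for an interval $I'$ that meets $I$ and has length $(1-\delta/4)|I|$.

We work in the rescaled variables. Replacing $u$ by $2-u$ if necessary, we may assume that $u\ge1$ on half of $B_{1/2}$. By \eqref{eq:small},
\[
\cR(u)+\cR(2-u)\le C(\Lambda-1)\varkappa\le\delta^N\eps .
\]
Apply Proposition~\ref{prop:growth}(b) to $u$ and Proposition~\ref{prop:growth}(a) to $2-u$. For $I'=[\delta,2+\delta/2]$ and $g'=\dist(u,I')$ we get $\int_{B_{1/2}}f(g')\le C\eps$. Also, $g'\le g+1$ in $\R^d$.

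Let $H=1-\delta/4$. Since $f(H/\theta^s)\ge c\theta^{-s_0}$, the two quantities associated with $(I',\theta)$ satisfy
\begin{align*}
\frac{\theta^{-d}}{f(H/\theta^s)}\int_{B_\theta}f\Big(\frac{g'}{\theta^s}\Big)&\le C\theta^{-d-q}\eps=C\delta^{N+1},\\
\frac{1-s}{f(H/\theta^s)}\int_{B_\theta^c}f\Big(\frac{g'}{|y|^s}\Big)\frac{\dd y}{|y|^d}&\le C\theta^{s_0}\big((1-s)(\theta^{-d-q}\eps+1)+\cT(g)\big)\le C\varkappa\delta^{N+1}.
\end{align*}
This proves the claim.

\emph{Conclusion.} Let $H_0$ be the bracket in \eqref{eq:holder}; we may assume $H_0>0$. Since $\varkappa\ge\delta^C$, the pair $(I_0,R/4)$ is admissible for $I_0=[-\delta^{-C}H_0,\delta^{-C}H_0]$ with $C$ large. We obtain admissible pairs $(I_j,\theta^jR/4)$ with $|I_j|=(1-\delta/4)^j|I_0|$.

Consecutive intervals meet, so they converge to a number $u^*(x_1)$, which lies within $4|I_j|/\delta$ of every point of $I_j$. By Jensen's inequality, the average of $\dist(u,I_j)$ over $B_{\theta^jR/4}(x_1)$ is at most $C|I_j|$. Define $\alpha'$ by $\theta^{\alpha'}=1-\delta/4$, so that $\alpha'\ge\delta^C$. Then
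\[
|u^*(x_1)|\le\delta^{-C}H_0,\qquad\fint_{B_r(x_1)}|u-u^*(x_1)|\le\delta^{-C}(r/R)^{\alpha'}H_0\quad\text{for }r\le R/4.
\]
Thus $u^*=u$ at Lebesgue points. Comparing these averages at two nearby points gives \eqref{eq:holder}, since $\delta\ge\exp(-C\Lambda^{1/(p-1)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}(i)]
Here constants may depend on $s$. Let $B_{4r}\Subset\Omega$, with arbitrary center, and put $\phi(r)=\E(u;B_r)$. Let $a$ be the mean of $u$ on $A=B_{4r}\setminus B_r$. The quantity $P=\phi(4r)-\phi(r)$ is the energy of the pairs with no point in $B_r$ and at least one point in $A$. By Jensen's inequality,
\[
r^{-sp}\int_A|u-a|^p+r^d\int_{B_{4r}^c}\frac{|u(y)-a|^p}{\dist(y,B_r)^{d+sp}}\dd y\le CP .
\]
Let $\zeta$ be a cutoff for $(r,3r)$ and $v=u-\zeta(u-a)$. The left side above controls $\E(v;B_r)$. The other pairs of $\cC(B_{2r})$ have a point $x\in A$, and $Dv\le Du+|u(x)-a|D\zeta$ there. Hence $\phi(r)\le\Lambda\E(v;B_{2r})\le C\Lambda P$.

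Filling the hole and iterating, we get $\phi(r)\le C'r^{\beta}$ for some $\beta>0$, locally uniformly in the center. The mean of $|u-\fint_{B_r}u|^p$ over $B_r$ is at most $Cr^{sp-d}\phi(r)$, so Campanato's criterion applies.
\end{proof}

\section{Harnack inequality}\label{sec:harnack}

We combine the growth lemma with Theorem~\ref{thm:holder} through the point selection argument of Krylov and Safonov.

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Here constants may depend on $\Lambda$. Let $x_0=0$, $R=1$ and $E(u)=(1-s)\int_{B_1}f(|u|)+\cT(u)$. We first prove
\begin{equation}\label{eq:H1}
\sup_{B_{1/2}}u\le C\Big(\inf_{B_{1/2}}u+f^{-1}(E(u))\Big).
\end{equation}
By scaling we may assume that the bracket equals $1$.

For $|z|\le3/4$, $r\le1/4$ and $h\ge1$, the rescaled function $\tilde u=u(z+r\,\cdot)/h$ satisfies $\cN(\tilde u_-)\le E(\tilde u)\le Cr^{-d-q}/h$. Suppose that
\begin{equation}\label{eq:P}
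|B_{r/2}(z)\cap\{u\ge h\}|\ge|B_{r/8}|.
\end{equation}
Then $1-s\le CE(\tilde u)$, so also $\cR(\tilde u)\le CE(\tilde u)$. For every $L$ allowed in Proposition~\ref{prop:growth}, with $\delta_L=2^{-3L-1}$, it follows that
\begin{equation}\label{eq:G}
|B_{r/2}(z)\cap\{u<\delta_Lh\}|\le C2^{-\chi^L}r^d\qquad\text{if }h\ge C_Lr^{-d-q}.
\end{equation}
Fix $L$ with $C2^{-\chi^L}\le|B_{1/8}|$. Then \eqref{eq:G} implies \eqref{eq:P} at the level $\delta_Lh$, both for $(z,2r)$ and for $(z',r)$ with $|z-z'|\le r/4$.

Let $\beta=\max\{d+q,3L+1\}$, and let $A=\max_{|x|\le3/4}(3/4-|x|)^\beta u(x)$ be attained at $x_1$. Suppose that $A$ is large. Put $\rho=(3/4-|x_1|)/2$ and $M=u(x_1)=A(2\rho)^{-\beta}$. Then $u\le2^\beta M$ in $B_\rho(x_1)$, and $\Tail_f(u;x_1,\rho)\le C\rho^{-d-q}\le M$. By Theorem~\ref{thm:holder}, $u\ge M/2$ in $B_{c\rho}(x_1)$.

Thus \eqref{eq:P} holds for $z=x_1$, a dyadic radius $r\le1/4$ comparable to $\rho$, and $h=cAr^{-\beta}$. We double the radius until $r=1/4$, keeping $h=cAr^{-\beta}$. Then we move the center, in at most $20$ steps, to a point $x_2\in\overline B_{1/2}$ with $u(x_2)\le1$. The condition in \eqref{eq:G} holds at each step because $A$ is large. We obtain \eqref{eq:P} for $(x_2,1/4)$ at a level $c'A$.

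Apply \eqref{eq:G} once more with a larger integer $L'$. For $A$ large depending on $L'$,
\[
|B_{1/8}(x_2)\cap\{u<c'\delta_{L'}A\}|\le C2^{-\chi^{L'}}.
\]
On the other hand, $u\le8^\beta A$ in $B_{1/8}(x_2)$. By Theorem~\ref{thm:holder}, $u(x)\le1+CA|x-x_2|^\alpha$ in $B_{1/16}(x_2)$. For large $A$, the set above therefore has measure at least $c\,\delta_{L'}^{d/\alpha}$. This is a contradiction for a fixed large $L'$. Hence $A\le C$, which proves \eqref{eq:H1}.

Now let $\tau=f(\Tail_f(u;0,1/2))$. Then $E(u)\le C\tau+(1-s)\int_{B_{1/2}}f(u)$. The last term contributes at most $C(1-s)^{1/q}\sup_{B_{1/2}}u$ to \eqref{eq:H1}, and it is absorbed if $1-s$ is small. Otherwise $1-s\ge c$, and \eqref{eq:energy} gives
\[
\int_{B_{1/2}}f(u)\le C\E_{7/8}(u)+C\int_{B_{7/8}\setminus B_{1/2}}f(u)\le C\tau .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:noDG}
Let $f(t)=t^p$ and $\Lambda>1$. Let $u=\one_F+\eps\phi$, where $F\subset B_3\setminus B_2$ has positive measure and $0\le\phi\in C_c^\infty(B_{1/4})$ is nonzero. Let $a(x)$ and $b(x)$ be the integrals of $(1-s)|x-y|^{-d-sp}$ over $y\in F$ and $y\in B_3^c$, respectively. If $v=u$ outside $S\subset B_1$, then $\E(u;S)\le2\int_S(a+C\eps)$, while
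\[
\E(v;S)\ge2\int_S\big(a|1-v|^p+b|v|^p\big)\ge2\int_Sa\big(1+(a/b)^{1/(p-1)}\big)^{1-p}.
\]
Choosing first $|F|$ and then $\eps$ small, we see that $u$ is a $\Lambda$-quasiminimizer in $B_1$. It is nonnegative in $\R^d$, and $\inf_{B_{1/2}}u=0<\sup_{B_{1/2}}u$. By \cite[Theorem 1.1]{CKW23}, it belongs to none of the De Giorgi classes $G(B_1;q,c,s,f)$ considered there.
\end{remark}

\section{Unbounded minimizers}\label{sec:examples}

In this section $f(t)=t^p$ and $\Omega=B_1$. We write $j(t)=|t|^{p-2}t$ and $\dd\pi=\pi(x,y)\dd y\dd x$, where $\pi(x,y)=(1-s)|x-y|^{-d-sp}$. The letters $U,V,\Phi$ denote the increments of $u,v,\varphi$; for example, $U=u(x)-u(y)$. A \emph{competitor} is a function $v$ with $v=u$ outside $B_1$ and $\E(v;B_1)<\infty$. Integrals with respect to $\pi$ are taken over $\cC(B_1)$.

\begin{lemma}\label{lem:near}
Let $M=|\nabla u(x)|>0$ and $|\nabla^2u|\le C_1M/\rho$ in $B_\rho(x)$. Then, for $0<r<\rho$,
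\[
\Big|\int_{B_\rho(x)\setminus B_r(x)}j(U)\pi\dd y\Big|\le CM^{p-1}\rho^{p(1-s)-1},\qquad\int_{B_\rho(x)}|U|^p\pi\dd y\asymp M^p\rho^{p(1-s)} .
\]
The first integral converges as $r\to0$. The constants depend only on $d,p,C_1$.
\end{lemma}

\begin{proof}
Let $l=\nabla u(x)\cdot(x-y)$, so that $|U-l|\le C_1M|x-y|^2/\rho$. The integral of $j(l)\pi$ over the annulus vanishes, and
\[
|j(U)-j(l)|\le C\big(|l|^{p-2}+(M|x-y|)^{p-2}\big)|U-l|.
\]
Since $p>1$, the function $|l|^{p-2}$ is integrable on spheres around $x$. This gives the first estimate and the convergence. For the second, $|U|\le CM|x-y|$, and the reverse inequality holds in a fixed cone of directions when $|x-y|<c\rho$.
\end{proof}

\subsection{Integrands depending on the increment}

\begin{proof}[Proof of Theorem~\ref{thm:dich}(ii)]
Here constants depend on $d,p,s$, locally uniformly in $s$. Let $\gamma=(d-sp)/(2p)$, $u=|x|^{-\gamma}$ and $\beta=d-(\gamma+s)p>0$. Then $u$ has finite energy on every ball.

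\emph{The coefficient.} Fix a nonzero $\vartheta\in C_c^\infty((1,2))$ with $0\le\vartheta\le1$, and put
\[
\Theta=\vartheta(|y|/|x|)-\vartheta(|x|/|y|),\qquad\omega=(|x|+|y|)^\gamma .
\]
By symmetry, homogeneity and Lemma~\ref{lem:near},
\[
\mathrm{p.v.}\!\int j(U)\pi\dd y=c_1|x|^{\beta+\gamma-d},\qquad\int\Theta\omega|U|^p\pi\dd y=c_2|x|^{\beta+\gamma-d}.
\]
We have $c_2>0$. Indeed, integrate over $x\in B_1$. The part $y\in B_1$ cancels by antisymmetry, and $\Theta\ge0$ is not identically zero for $y\notin B_1$. With $\kappa=-pc_1/c_2$, it follows that
\begin{equation}\label{eq:EL}
\iint\big(pj(U)+\kappa\Theta\omega|U|^p\big)\Phi\dd\pi=0
\end{equation}
for $\varphi\in C_c^\infty(B_1)$. The bracket is bounded by $C|U|^{p-1}$. By dilation and mollification, \eqref{eq:EL} extends to $\varphi=v-u$ for every competitor $v$.

For $M\ge\kappa^2+1$ define
\[
k=1+\frac{\kappa\Theta\tau+M\tau^2}{1+\tau^2},\qquad\tau=\omega\cdot(\xi-\xi'-U).
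\]
Then $1/2\le k\le1+|\kappa|+M$, so $2k$ satisfies \eqref{eq:k}. We show that $u$ is the unique minimizer when $M$ is large.

\emph{Reduction to annuli.} For a competitor $v=u+\varphi$ we have $\tau=\omega\Phi$. By convexity of $|\cdot|^p$ and \eqref{eq:EL},
\[
\I(v)-\I(u)\ge\iint\Big[\frac{M\tau^2}{1+\tau^2}|V|^p+\kappa\Theta\tau\Big(\frac{|V|^p}{1+\tau^2}-|U|^p\Big)\Big]\dd\pi .
\]
Let $A=B_4\setminus B_1$. On $A\times A$, the second term is bounded in absolute value by $C|\Theta|\min\{1,\Phi^2\}(1+|V|^p)$, and $|x-y|\ge c$ where $\Theta\ne0$. The sets $2^iA\times2^iA$, $i\in\mathbb Z$, have bounded overlap and cover $\{\Theta\neq0\}$.

Let $\Phi_i$ and $V_i$ be the increments of $2^{i\gamma}\varphi(2^i\cdot)$ and $2^{i\gamma}v(2^i\cdot)$. With respect to Lebesgue measure on $A\times A$, put
\[
o_i=\iint\min\{1,\Phi_i^2\},\qquad e_i=\iint|V_i|^p,\qquad P_i=\iint\min\{1,\Phi_i^2\}|V_i|^p .
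\]
Then $o_i\le C$, $o_i=0$ for $i\ge0$, and
\begin{equation}\label{eq:blocks}
\I(v)-\I(u)\ge\sum_i2^{i\beta}\big((cM-C)P_i-Co_i\big).
\end{equation}

\emph{A four-point inequality.} We claim that $o_ie_i\le CP_i$. Given $x_1,\dots,x_4$, let $a=|\varphi(x_1)-\varphi(x_2)|$ and $b=|v(x_3)-v(x_4)|$. Then some pair of these points has $|\Phi|\ge a/2$ and $|V|\ge b/3$. Indeed, $x_3$ and $x_4$ are joined, through $x_1$ or $x_2$ or both, by at most three pairs with $|\Phi|\ge a/2$. Hence $\min\{1,a^2\}b^p$ is at most $C$ times the sum of $\min\{1,\Phi^2\}|V|^p$ over the six pairs. The claim follows by applying this to the rescaled functions and integrating over $A^4$.

\emph{Summation.} Call $i$ flat if $e_i<\eps_0$, where $\eps_0$ is small. If $i$ is not flat, then $o_i\le CP_i$. If $i$ is flat, then $\Phi_i=V_i-U$ is close to $-U$ in measure on $(B_4\setminus B_2)^2$, and so $o_{i+1}\ge c$.

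Every maximal run of consecutive flat indices therefore has a largest element $i$. Since $\beta>0$, the run contributes at most $C2^{i\beta}\le C2^{i\beta}o_{i+1}\le C2^{i\beta}P_{i+1}$ to $\sum_n2^{n\beta}o_n$. Thus $\sum_i2^{i\beta}o_i\le C\sum_i2^{i\beta}P_i$. For large $M$, \eqref{eq:blocks} gives $\I(v)-\I(u)\ge\sum_i2^{i\beta}o_i$, which is positive unless $v=u$ a.e.
\end{proof}

\subsection{Sharpness of the logarithmic threshold}
Let $1<p<d$. From now on constants depend only on $d$ and $p$, and we write $t=t(x)=x_d/|x|$. We need a Hardy inequality on thin conical layers.

\begin{lemma}\label{lem:trace}
Let $s\ge s_1$, $|\tau|\le3/5$ and $0<\lambda\le1/10$. If $g\in L^p(\{t>\tau\})$ has bounded support, then
\[
\int_{\{\tau<t\le\tau+\lambda\}}|g|^p|x|^{-sp}\dd x\le C\lambda\,\E_{\{t>\tau\}}(g).
\]
\end{lemma}

\begin{proof}
The bi-Lipschitz map $(x',x_d)\mapsto(x',x_d-\tau(1-\tau^2)^{-1/2}|x'|)$ takes the cone onto $\{x_d>0\}$ and the layer into $\{0<x_d\le3\lambda|x'|\}$. After this change of variables, extend $g$ evenly to $\R^d$. On the segment $J=\{x'\}\times(0,|x'|)$, \eqref{eq:morrey} gives
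\[
\sup_J|g|^p\le C|x'|^{-1}\int_J|g|^p+C|x'|^{sp-1}\E_J(g).
\]
Multiply by $3\lambda|x'|^{1-sp}$ and integrate in $x'$. The first term is controlled by the inequality of Maz'ya and Shaposhnikova \cite[Theorem 2]{MS02},
\[
\int_{\R^d}|g|^p|x|^{-sp}\dd x\le C(d,p)(d-sp)^{-p}\E_{\R^d}(g).
\]
For the second, let $\omega(h)=\|g(\cdot+h)-g\|_p^p$. Then $\omega(re_d)\le2^p\fint_{B_{r/4}(re_d/2)}\omega$. Integrating against $(1-s)r^{-1-sp}\dd r$ gives $\int\E_J(g)\dd x'\le C\E_{\R^d}(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Theorem~\ref{thm:dich}(ii), we may assume that $K=|\log(1-s)|$ is large. Thus $1-s=e^{-K}$. Put
\[
\gamma=Ke^{-K},\qquad\varrho=|x|^{-\gamma},\qquad a(t)=\cosh^{-2}(Kt),\qquad b(t)=a(t)+e^{-K},
\]
and
\[
u=\varrho\,(2+\tanh Kt),\qquad\sigma=\eps_0\varrho\, b,
\]
where $\eps_0=\eps_0(d,p)\le1/4$ is fixed in Step 1. Note that $|a'|\le2Ka$ and $e^{-2K|t|}\le a\le4e^{-2K|t|}$. The coefficient is
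\[
k(x,y,\xi,\xi')=1+(\Lambda-1)\max\{m(x,\xi),m(y,\xi')\},\qquad m(x,\xi)=\min\Big\{1,\frac{|\xi-u(x)|}{\sigma(x)}\Big\}.
\]
With $m(0,\xi)=1$, it is locally Lipschitz in all variables.

We write $G_g(x)=\int|g(x)-g(y)|^p\pi\dd y$, so that $\int_SG_g\le\E(g;S)\le2\int_SG_g$. We also set
\[
L^*(x)=\sup_{r>0}\Big|\int_{B_r(x)^c}j(U)\pi\dd y\Big|,\qquad \dd W=|x|^{-(\gamma+s)p}\dd x.
\]
For large $K$ we have $d-(\gamma+s)p\ge(d-p)/2$, so $W$ is finite on balls.

\emph{Step 1: pointwise estimates.} We claim that
\begin{gather}
12p\,\sigma L^*\le2^{-p'}G_u,\label{eq:p1}\\
G_u+G_\sigma\le C\big(K^pa^p\one_{\{|t|<1/2\}}+e^{-K}\big)|x|^{-(\gamma+s)p},\qquad G_\varrho\le Ce^{-K}|x|^{-(\gamma+s)p}.\label{eq:p2}
\end{gather}
By homogeneity, let $|x|=1$. The radial derivative of $u$ has size comparable to $Ke^{-K}$, and the tangential gradient has length $Ka\sqrt{1-t^2}$. Since $a\le4e^{-K}$ for $|t|\ge1/2$, we get $|\nabla u(x)|\asymp Kb$. In $B_{1/K}(x)$ the function $b$ varies by a bounded factor, $|\nabla^2u|\le CK^2b$ and $|\nabla\sigma|\le CKb$.

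We apply Lemma~\ref{lem:near} with $\rho=1/K$ and note that $K^{p(1-s)}\asymp1$. The region $|x-y|>1/K$ contributes at most $CK^pe^{-K}$ to each of $L^*$, $G_u$ and $G_\sigma$. Hence
\[
L^*\le CK^p(b^{p-1}+e^{-K}),\qquad G_u\ge cK^pb^p.
\]
On the sets $F_\pm=\{1\le|x|<2,\ \pm t>1/2\}$ we have
\begin{equation}\label{eq:phases}
u-\sigma>2\ \text{ on }F_+,\qquad u+\sigma<7/4\ \text{ on }F_- .
\end{equation}
It follows that also $G_u\ge ce^{-K}$. By Young's inequality, $K^pbe^{-K}\le K^pb^p+K^pe^{-p'K}\le CG_u$. Therefore $bL^*\le CG_u$, and \eqref{eq:p1} holds for small $\eps_0$.

For \eqref{eq:p2}, the region $|x-y|<1/K$ contributes $CK^pb^p$, which has the required size. If $|t|\le1/(2p)$, the same is true of $CK^pe^{-K}$, since $e^{-K}\le a^p$. If $|t|>1/(2p)$, then $|\nabla u|+|\nabla\sigma|\le CKe^{-K/(2p)}$ in $B_c(x)$. The region $1/K<|x-y|<c$ then contributes at most $Ce^{-K}K^{2p}e^{-K/2}\le Ce^{-K}$, and the region $|x-y|>c$ at most $Ce^{-K}$. Finally, $|1-\varrho(y)|\le\gamma\,|\log|y||\max\{1,\varrho(y)\}$ gives $G_\varrho\le C\gamma^p\le Ce^{-K}$.

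\medskip
Now fix a competitor $v$, and let $S_n=\{|v-u|>n\sigma\}\subset B_1$. In Steps 2 and 3 we prove
\begin{equation}\label{eq:key}
\int_{S_3}(G_u+G_\sigma)\le CK^{p-1}\E(v;S_1).
\end{equation}

\emph{Step 2: long-range interactions.} We show that
\begin{equation}\label{eq:long}
e^{-K}W(S_1)\le C\E(v;S_1).
\end{equation}
Let $D_i=B_{2^{i+1}}\setminus B_{2^i}$. Call $i$ good if $|S_1\cap D_i|\le|2^iF_+|/2$, and bad otherwise. All $i\ge0$ are good.

Let $i$ be good and $x\in D_i\cup D_{i-1}$. By \eqref{eq:phases}, $|v(x)-v(y)|\ge2^{-i\gamma}/8$ for all $y$ in one of the two sets $2^iF_\pm\setminus S_1$. Thus $G_v(x)\ge ce^{-K}|x|^{-(\gamma+s)p}$.

If $i$ is the largest element of a maximal run of bad indices, then this lower bound holds on $D_i$, because $i+1$ is good. The annuli of the whole run have $W$-measure at most $W(B_{2^{i+1}})\le CW(S_1\cap D_i)$. Summing over the good indices and the runs gives \eqref{eq:long}.

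\emph{Step 3: short-range interactions.} We show that
\begin{equation}\label{eq:short}
\int_{S_3\cap\{|t|<1/2\}}a^p\dd W\le CK^{-1}\E(v;S_1).
\end{equation}
Consider first $S_3^-=\{v<u-3\sigma\}$. Write $u-\sigma=\varrho\,\phi(t)$. Then $0<\phi<3$ and $Ka/2\le\phi'\le2Ka$. Let $\lambda=\eps_0/(10K)$ and $h_i=\phi(i\lambda)$. For $|i\lambda|\le3/5$ put
\[
g_i=\min\{(h_i\varrho-v)_+,\ (h_i-h_{i-1})\varrho\},\qquad T_i=\{i\lambda<t\le(i+1)\lambda\}.
\]
In the cone $\{t>i\lambda\}$, the function $g_i$ vanishes outside $S_1$. On $T_i$ we have $\phi(t)-h_{i-1}\le\eps_0a(t)$. Hence on $T_i\cap S_3^-$ we get $v<h_{i-1}\varrho$, and so $g_i=(h_i-h_{i-1})\varrho\ge ca\varrho$. Lemma~\ref{lem:trace} gives
\[
\int_{T_i\cap S_3^-}a^p\dd W\le C\lambda\,\E_{\{t>i\lambda\}}(g_i).
\]
The $g_i$ are piecewise linear functions of $(v,\varrho)$ with $\sum_i|\partial_vg_i|\le1$ and $\sum_i|\partial_\varrho g_i|\le6$. Therefore $\sum_iDg_i\le Dv+6D\varrho$. By \eqref{eq:p2} and \eqref{eq:long},
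\[
\sum_i\E_{\{t>i\lambda\}}(g_i)\le C\E(v;S_1)+C\E(\varrho;S_1)\le C\E(v;S_1).
\]
This proves \eqref{eq:short} for $S_3^-$. The map $v(x',x_d)\mapsto4\varrho-v(x',-x_d)$ fixes $u$ and exchanges the two parts of $S_3$, up to reflection. Since $\E(4\varrho-v;S_1)\le C\E(v;S_1)$, the estimate for $\{v>u+3\sigma\}$ follows as well. Together, \eqref{eq:p2}, \eqref{eq:long} and \eqref{eq:short} give \eqref{eq:key}.

\emph{Step 4: minimality.} Write $m(x)=m(x,v(x))$ and $\bar m=\max\{m(x),m(y)\}$. Let $\bar v=u+\varphi$ be the median of $u-3\sigma$, $v$ and $u+3\sigma$, and let $\bar V$ be its increment. Then $|\varphi|\le3\sigma m$. By Young's inequality,
\[
(1+\bar m)|\bar V|^p\ge pj(U)\bar V-(p-1)(1+\bar m)^{-\frac1{p-1}}|U|^p\ge|U|^p+pj(U)\Phi+2^{-p'}\bar m|U|^p .
\]
Restricting to $|x-y|>r$, using antisymmetry and letting $r\to0$, we find
\[
\Big|\iint j(U)\Phi\dd\pi\Big|\le2\int|\varphi|L^*\le6\int m\sigma L^*.
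\]
So \eqref{eq:p1} yields
\begin{equation}\label{eq:tube}
\iint(1+\bar m)|\bar V|^p\dd\pi\ge\I(u)+2^{-p'-1}\int mG_u .
\end{equation}
Outside $\cC(S_3)$ we have $\bar V=V$, and everywhere $D\bar v\le\max\{Dv,Du+3D\sigma\}$. By \eqref{eq:key}, the left side of \eqref{eq:tube} is at most
\[
\iint(1+\bar m)|V|^p\dd\pi+CK^{p-1}\E(v;S_1).
\]
Since $\bar m=1$ on $\cC(S_1)$, this is at most $\I(v)$ when $\Lambda\ge2+CK^{p-1}$. Hence $\I(v)\ge\I(u)$, with equality only if $m=0$ a.e., that is, only if $v=u$. Finally, $u\ge|x|^{-\gamma}$, and $u$ is smooth and bounded outside $B_1$.
\end{proof}

\end{document}
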